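\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\S{\mathbb{S}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathscr{R}}
\def\hR{\widehat R}
\def\hxi{\hat\xi}
\def\op{\mathrm{op}}
\def\Tr{\mathrm{Tr}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\title{Ridgeless Interpolation with Learned Features:\\ Exact Risk and Multiple Descent in Two-Layer Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The risk of minimum norm interpolation is known exactly in many models whose features are fixed in advance. We compute it in a model whose features are learned. The estimator is the two-layer network of smallest weight norm that fits noisy data, with both layers optimized. The inputs are uniform on a sphere in $\R^d$, and the sample size is $n\asymp d^k$ for an integer $k\ge3$. We show that every component of the target with small network norm is learned, whatever its degree. On the remainder, the network has the risk of ridge regression on the spherical harmonics of degree $k$. The ridge penalty is self-induced, and solves a scalar equation involving the Parisi formula of a spherical spin glass. The formula covers weight decay, approximate interpolation and, for $k\ge4$, the exact minimum norm interpolator. For ReLU networks it gives a peak of the test error at every even $k\ge4$, lower than the corresponding peak of the random features kernel.
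\end{abstract}

\section{Introduction}

Why can a neural network fit noisy labels exactly and still predict well? Hastie, Montanari, Rosset and Tibshirani \cite{HMRT} studied this question through minimum norm least squares. They computed its risk, and found double descent in the resulting formula. Their link to neural networks passes through linearization, and they caution that an interpolator which learns its features may behave quite differently.

This paper treats such an interpolator. We observe i.i.d.\ pairs $(x_i,y_i)$ with
\begin{equation}\label{eq:model}
x_i\sim\mathrm{Unif}(\sqrt d\,\S^{d-1}),\qquad y_i=f_*(x_i)+\epsilon_i,\qquad \epsilon_i\sim N(0,\sigma^2),\qquad i\le n,
\end{equation}
where the noise is independent of the inputs. We consider the network $\hat f(x)=\sum_ja_j\varphi(w_j^Tx)$ that solves
\begin{equation}\label{eq:minnorm}
\text{minimize }\ \sum_j|a_j|\quad\text{subject to}\quad \|w_j\|_2=1\ \text{ for all }j,\qquad \hat f(x_i)=y_i\ \text{ for all }i.
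\end{equation}
The minimum is over both layers and over the width. For the ReLU activation this is the interpolator of smallest $\sum_j(a_j^2+\|w_j\|_2^2)$, that is, the ridgeless limit of weight decay \cite{NTS,Bach}. It is nonlinear in $y$ and has no closed form.

\subsection{Summary of results}

We fix $k\ge3$, and let $\gamma\in(0,\infty)$ be the limit of $d^k/(k!\,n)$. The target is $f_*=f_0+f_k$. Here $f_0$ is an arbitrary network of norm $o(\sqrt{n/d})$, and $f_k$ is a random spherical harmonic of degree $k$, possibly zero.

\begin{description}
\item[Exact risk.] The risk converges to an explicit function $\cR(\kappa)$, where $\kappa$ solves the scalar equation \eqref{eq:fixed}. We also obtain the leading constant of the minimum norm (Theorem \ref{thm:ridgeless}).
\item[Feature learning.] The limit does not depend on $f_0$. In contrast, rotationally invariant kernel methods learn nothing of degree above $k$ at this sample size \cite{GMMM,XHMLP}.
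\item[Multiple descent.] If $f_k=0$, the risk is positive for each $\gamma$ and vanishes as $\gamma\to0$ or $\gamma\to\infty$. Thus more data first hurts and then helps, even though the network is never short of parameters (Corollary \ref{cor:peak}).
\item[Weight decay.] The same formula gives the risk under weight decay, for all networks with $\gg n$ parameters that minimize the penalized loss (Theorem \ref{thm:ridge} and Corollary \ref{cor:width}).
\end{description}

The results have the following limits. The scale $n\asymp d^2$ is not covered. At $k=3$ we treat vanishing training error, but not exact interpolation. The squared error is truncated at a level that is sent to infinity after $d$; for the untruncated risk we obtain the formula only as a lower bound. Finally, the theorems concern global minimizers and near-minimizers, and say nothing about the time needed to find them.

\subsection{Connection to linear models}

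The function $\cR(\kappa)$ is the risk of isotropic ridge regression given in \cite{HMRT}, at aspect ratio $\gamma$ and penalty $\gamma\kappa$. So the linear formula survives feature learning, but with a different amount of regularization. Let $\mu_\ell$ be the Hermite coefficients of $\varphi$. If the first layer is random and frozen, the interpolating kernel machine has self-induced ridge $\sum_{\ell>k}\mu_\ell^2/\mu_k^2$ \cite{Mis,XHMLP}. If the first layer is optimized, we find
\[
\kappa=\frac{\sum_{\ell>k}\omega_\ell\,\mu_\ell^2}{\omega_k\,\mu_k^2},
\]
where $\omega_\ell$ measures how the ground state energy of a spin glass responds to its interactions of order $\ell$.

A spin glass appears for the following reason. By duality, each neuron of \eqref{eq:minnorm} maximizes a function of the form $w\mapsto|\sum_i\alpha_i\varphi(w^Tx_i)|$. We show that this function has the ground state energy of a spherical spin glass, and that the noise can be fitted by spreading the neurons over its near-maximizers.

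\subsection{Related work}

For fixed features, the theory started in \cite{HMRT} now covers random features \cite{MM,HLM}, infinite-dimensional covariates \cite{CM}, and kernels with $n\asymp d^k$ \cite{Mis,XHMLP,MS}. The last group of papers is our benchmark for the lazy regime.

With learned features, the closest exact results are for quadratic activations, where weight decay becomes a nuclear norm penalty \cite{ETZK,MBB,Gir}. That reduction to a matrix problem is not available for other activations. Montanari and Urbani \cite{MU} study the training of general two-layer networks up to interpolation, using dynamical mean field theory and a Gaussian approximation. The overfitting of ReLU networks has been analyzed in one dimension \cite{JVS}, and in classification with $d\gtrsim n$ \cite{KYS,KGMMN}. Minimum norm interpolation for general norms is treated in \cite{KZSS} for Gaussian features, and in \cite{BS} for features with independent coordinates. Like \cite{BS}, we work with the dual problem. To our knowledge, no earlier result gives the limiting risk of \eqref{eq:minnorm} in high dimension for a non-polynomial activation.

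Several ideas in the proofs come from elsewhere. Ground state energies are related to Rademacher complexity in \cite{AAKZ}, and to the optimization of single neurons in \cite{MZ}. The existence of many nearly orthogonal near-ground states, and its link with Hermite expansions in the disorder, is a theme of \cite{Cha}; see also \cite{HS}. Lemma \ref{lem:decouple} adapts the principle that differential privacy bounds the information an output carries about a sample \cite{RRST}.

\subsection{Outline}

Section \ref{sec:prelim} sets up the model. Sections \ref{sec:ridgeless} and \ref{sec:ridge} state the results for interpolation and for weight decay. Section \ref{sec:outline} reduces them to three propositions. The proofs are completed in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Data model and risk}

A \emph{network} is a function $f(x)=\int\varphi(w^Tx)\,\nu(dw)$, where $\nu$ is a finite signed measure on $\S^{d-1}$. Its norm $\|f\|$ is the least total variation of such a measure. When \eqref{eq:minnorm} is feasible, the least norm of an interpolating network is attained, and by Carath\'eodory's theorem it is attained with finitely many neurons. We set
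\[
M=\sqrt{n/d},\qquad \hR(f)=\frac1n\sum_{i=1}^n(y_i-f(x_i))^2 .
\]

Let $Y_\ell=(Y_{\ell,1},\dots,Y_{\ell,B_\ell})$ be an orthonormal basis of the spherical harmonics of degree $\ell$, so that $B_\ell\sim d^\ell/\ell!$. We write $Y_\ell(x)$ for $Y_\ell(x/\sqrt d)$. Then
\begin{equation}\label{eq:expand}
\varphi(w^Tx)=\sum_{\ell\ge0}\mu_{\ell,d}\,B_\ell^{-1/2}\,Y_\ell(w)^TY_\ell(x).
\end{equation}
For Lipschitz $\varphi$, the sequence $(\mu_{\ell,d})_\ell$ converges in $\ell_2$ to the sequence $(\mu_\ell)_\ell$ of coefficients of $\varphi$ in the orthonormal Hermite basis, and $\sum_\ell\ell\mu_\ell^2<\infty$.

\begin{assumption}\label{ass}
The data follow \eqref{eq:model} with fixed $\sigma>0$, and the following hold as $d\to\infty$.
\begin{enumerate}
\item[(a)] $B_k/n\to\gamma\in(0,\infty)$ for a fixed integer $k\ge3$.
\item[(b)] $\varphi$ is Lipschitz and $\mu_k\ne0$. For each $\ell<k$, either $\mu_\ell\neq0$, or $\mu_{\ell,d}=0$ for all $d$.
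\item[(c)] $f_*=f_0+f_k$. Here $f_0$ is a deterministic network with $\|f_0\|=o(M)$, and $f_k=rB_k^{-1/2}b^TY_k$, where $r\ge0$ is fixed and $b\sim N(0,I)$ is independent of the inputs and the noise.
\end{enumerate}
\end{assumption}

Condition (b) holds for the ReLU at every even $k$, and for the error function at every odd $k$. It implies that $\varphi$ is not a polynomial. Condition (c) allows $f_0$ to be, for instance, any network with $o(d^{k-1})$ neurons whose output weights have bounded $\ell_2$ norm.

For a test point $x_0$ and a level $T>0$, let $R_T(f)=\E_{x_0}\min\{(f(x_0)-f_*(x_0))^2,T\}$. We say that a sequence of estimators $f_d$ has \emph{limiting risk} $R$ if
\[
\lim_{T\to\infty}\limsup_{d\to\infty}\P\big(|R_T(f_d)-R|>\eps\big)=0\qquad\text{for every }\eps>0 .
\]

\subsection{Ground state energy}

Let $\xi(q)=\sum_{\ell\ge3}c_\ell q^\ell$, with $c_\ell\ge0$ and $0<\xi'(1)<\infty$. Define
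\begin{equation}\label{eq:parisi}
\cP(\xi)=\min_z\ \frac12\int_0^1\Big(\xi''(q)z(q)+\frac1{z(q)}\Big)dq ,
\end{equation}
where $z:[0,1]\to[0,\infty)$ is continuous, concave and nonincreasing. Since $z(0)(1-q)\le z(q)\le z(0)$, minimizing sequences are bounded. Helly's theorem then gives a minimizer, which is unique by strict convexity.

\begin{proposition}[\cite{CS,JT}]\label{prop:parisi}
Let $\bar H$ be the centered Gaussian process on $\S^{d-1}$ with covariance $\xi(w^Tw')$. Then $d^{-1/2}\,\E\max_w\bar H(w)\to\cP(\xi)$.
\end{proposition}

The cited results include all polynomial $\xi$, and the general case follows by truncation. Indeed, suppose the discarded tail has derivative $\eps^2$ at $1$. It changes the expected maximum by at most $\eps\sqrt d$, by Sudakov--Fernique comparison with a linear process. It changes $\cP$ by at most $\eps$, as one sees on replacing $z$ by $\min(z,1/\eps)$.

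\section{Ridgeless interpolation}\label{sec:ridgeless}

\subsection{Prediction risk}

Let $\rho$ be the Marchenko--Pastur law that is the limiting spectrum of $ZZ^T/p$, where $Z\in\R^{n\times p}$ is standard Gaussian and $p/n\to\gamma$. Put $\Gamma(s)=\sigma^2+r^2s$ and $\xi_>(q)=\sum_{\ell>k}\mu_\ell^2q^\ell$.

\begin{definition}[Predicted risk]\label{def}
For $\kappa>0$, let
\[
u_\kappa^2=\int\frac{s\,\Gamma(s)}{(s+\kappa)^2}\,d\rho,\qquad v_\kappa^2=\int\frac{\Gamma(s)}{(s+\kappa)^2}\,d\rho,\qquad \xi_\kappa(q)=u_\kappa^2\mu_k^2q^k+v_\kappa^2\,\xi_>(q).
\]
Let $\cE_\kappa=\cP(\xi_\kappa)$, and let $z_\kappa$ be the minimizer in \eqref{eq:parisi}. Define
\[
\omega_\ell=\ell(\ell-1)\int_0^1q^{\ell-2}z_\kappa(q)\,dq,\qquad \chi_1(\kappa)=\omega_k\mu_k^2,\qquad \chi_0(\kappa)=\sum_{\ell>k}\omega_\ell\mu_\ell^2 ,
\]
and
\[
\cR(\kappa)=r^2\Big\{1-\frac1\gamma\int\Big(1-\frac{\kappa^2}{(s+\kappa)^2}\Big)d\rho\Big\}+\frac{\sigma^2}{\gamma}\int\frac{s}{(s+\kappa)^2}\,d\rho .
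\]
\end{definition}

\begin{lemma}\label{lem:scalar}
Let $\lambda_{\max}=\lim_{\kappa\to\infty}\kappa\,\cE_\kappa$. For $0\le\lambda<\lambda_{\max}$, the equation
\begin{equation}\label{eq:fixed}
\kappa=\frac{\lambda}{\cE_\kappa}+\frac{\chi_0(\kappa)}{\chi_1(\kappa)}
\end{equation}
has a unique positive solution $\kappa_\lambda$. This solution is continuous in $\lambda$.
\end{lemma}

\begin{theorem}\label{thm:ridgeless}
Let Assumption \ref{ass} hold, and put $V=1/\chi_1(\kappa_0)$.
\begin{enumerate}
\item[(a)] Let $k\ge4$. With probability tending to one, \eqref{eq:minnorm} is feasible. Every choice of minimizer $\hat f$ satisfies $\|\hat f\|/M\to V$ in probability, and has limiting risk $\cR(\kappa_0)$.
\item[(b)] Let $k\ge3$. There are data-dependent networks with $\hR(f)=o_P(1)$ and $\|f\|/M\le V+o_P(1)$. Every such sequence satisfies $\|f\|/M\to V$ in probability, and has limiting risk $\cR(\kappa_0)$.
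\end{enumerate}
\end{theorem}

\subsection{Shape of the risk curve}

\begin{corollary}\label{cor:peak}
Let $r=0$ and $\kappa_{\rm lazy}=\sum_{\ell>k}\mu_\ell^2/\mu_k^2$. Then $\kappa_0>\kappa_{\rm lazy}$, and
\[
0<\cR(\kappa_0)<\cR(\kappa_{\rm lazy})\le\sigma^2\min\Big\{\frac{1\wedge\gamma}{|1-\gamma|},\ \frac1{4\gamma\kappa_{\rm lazy}}\Big\}.
\]
\end{corollary}

\begin{proof}
Write $z=z_{\kappa_0}$. Integration by parts gives $\omega_\ell=\ell z(1)+\int_0^1\ell q^{\ell-1}(-z'(q))\,dq$. The function $-z'$ is nonnegative and nondecreasing. Hence $\omega_\ell$ is strictly increasing in $\ell$, unless $z$ is a multiple of $1-q$. That case is excluded because $\int1/z<\infty$. Therefore $\kappa_0>\kappa_{\rm lazy}$. For $r=0$, the function $\cR$ is positive and strictly decreasing. Its limit at $0$ is the ridgeless variance $\sigma^2(1\wedge\gamma)/|1-\gamma|$ of \cite{HMRT}. Finally, $s/(s+\kappa)^2\le1/(4\kappa)$.
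\end{proof}

Thus overfitting is not benign at these sample sizes, even when the target is a single neuron. The peak is finite, and learning the features lowers it.

\section{Ridge regularization}\label{sec:ridge}

For $\lambda>0$, consider the penalized loss
\[
L_\lambda(f)=\frac1{2\lambda}\hR(f)+\frac{\|f\|}{M}.
\]
For the ReLU, minimizing $L_\lambda$ is the same as minimizing $\hR+(\lambda/M)\sum_j(a_j^2+\|w_j\|_2^2)$.

\begin{theorem}\label{thm:ridge}
Let Assumption \ref{ass} hold, let $0<\lambda<\lambda_{\max}$, and put $\kappa=\kappa_\lambda$. Every sequence of networks with $L_\lambda(f)\le\min L_\lambda+o_P(1)$ has limiting risk $\cR(\kappa)$. Moreover, in probability,
\[
\hR(f)\to\lambda^2v_\kappa^2/\cE_\kappa^2,\qquad \|f\|/M\to1/\chi_1(\kappa).
\]
\end{theorem}

\begin{corollary}\label{cor:width}
The same conclusions hold for the minimizers of $L_\lambda$ among networks with $N$ neurons, provided $Nd/n\to\infty$.
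\end{corollary}

\begin{proof}
We use Maurey's argument. Take an unrestricted minimizer, with measure $\nu$, and sample $N$ neurons from the normalization of $|\nu|$. This does not increase the norm. The expected mean squared change in the fitted values is at most $\|\nu\|^2N^{-1}\max_w n^{-1}\sum_i\varphi(w^Tx_i)^2=O_P(M^2/N)=o_P(1)$.
\end{proof}

\section{Proof outline for Theorems \ref{thm:ridgeless} and \ref{thm:ridge}}\label{sec:outline}

Let $X$ be the matrix of inputs, and $Q_\ell(w^Tw')=Y_\ell(w)^TY_\ell(w')/B_\ell$. Define the $n\times n$ matrices
\[
K_\ell=\big(Q_\ell(x_i^Tx_j/d)\big)_{ij},\qquad K=K_k,\qquad K_<=\sum_{\ell<k:\,\mu_\ell\ne0}K_\ell,\qquad S=(\kappa I+K+K_<)^{-1}.
\]
Given $X$, the vector $y^\circ=y-f_0(X)$ is centered Gaussian with covariance $\Gamma=\sigma^2I+r^2K$. Write $y^\circ=\Gamma^{1/2}g$ with $g\sim N(0,I_n)$, and let $\E_g$ denote expectation given $X$. Let $\mathsf k$ be the kernel whose matrix is $K+K_<$, and put
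\[
\alpha=\alpha_\kappa=Sy^\circ,\qquad h_\kappa(x)=\mathsf k(x,X)\,\alpha .
\]
Thus $h_\kappa$ is a polynomial ridge regression fit to $y^\circ$, and $\alpha$ is proportional to its residual. We use $\alpha$ as a dual certificate.

\begin{proposition}\label{prop:dual}
For every $\kappa>0$, we have $(nd)^{-1/2}\max_w|\alpha^T\varphi(Xw)|\to\cE_\kappa$ in probability.
\end{proposition}

The matching network is a Gibbs measure of the function $\alpha^T\varphi(Xw)$, averaged over small perturbations of the labels.

\begin{proposition}\label{prop:primal}
For every $\kappa>0$ there are networks $F$, depending on $(X,g)$, such that $\|F\|/M\le1/\chi_1+\delta$ with $\delta\ge0$ and $\E_g\delta=o_P(1)$, and
\[
y^\circ-F(X)=\Big(\kappa-\frac{\chi_0}{\chi_1}\Big)\alpha+\Delta g+e .
\]
Here the matrix $\Delta$ depends only on $X$, $\|\Delta\|_\op=o_P(1)$, and $\E\|e\|_2^2\le n\,d^{9/4-k}$ for large $d$.
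\end{proposition}

When $\kappa$ solves \eqref{eq:fixed}, these two statements close the duality gap. They show that $\min L_\lambda$ converges to
\begin{equation}\label{eq:D}
D(\lambda)=\frac1{\chi_1(\kappa)}+\frac{\lambda v_\kappa^2}{2\cE_\kappa^2},\qquad \kappa=\kappa_\lambda ,
\end{equation}
and they determine the training residuals. A leave-one-out argument then passes from residuals to test error.

\begin{proposition}\label{prop:risk}
Fix $T,\eps>0$ and $\lambda_1<\lambda_{\max}$. There is $\delta>0$ such that the following holds for each $\lambda\in(0,\lambda_1]$, with probability at least $1-\eps-o(1)$. Every network with $L_\lambda(f)\le D(\lambda)+\delta\lambda$ satisfies $|R_T(f)-R_T(f_0+h_{\kappa_\lambda})|\le\eps$.
\end{proposition}

The main obstacle is that $\alpha$ depends on $X$, and that the function $\alpha^T\varphi(Xw)$ is not isotropic given $X$. Lemma \ref{lem:decouple} removes it, by showing that samples from the Gibbs measure are nearly independent of $X$. This is where we need $n\gg d^2$.

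\appendix

\section{Kernel matrices and polynomial ridge regression}

Constants $C,c$ may depend on the model and on the fixed parameters $\kappa,\beta_0,t$. A quantity is \emph{negligible} if it is at most $e^{-d^c}$ for large $d$. We write $A\prec B$ if $\P(|A|>d^\eps B)$ is negligible for every $\eps>0$. Functions of $X$ and of the neurons used below are bounded by powers of $d$, so negligible events do not affect their expectations. We write $\|p\|_n^2=\|p\|_2^2/n$.

We use the following standard facts.

\begin{enumerate}
\item[(H1)] If the law of $(w,w')$ is invariant under simultaneous rotations, then by Schur's lemma $\E\,Y_\ell(w)Y_m(w')^T=1_{\{\ell=m\}}\E[Q_\ell(w^Tw')]\,I$. The same holds with a bounded invariant weight inside both expectations.
\item[(H2)] $Q_\ell(q)=\E(q+i\sqrt{1-q^2}\,U)^\ell$, where $U$ is a coordinate of a uniform point of $\S^{d-2}$. Hence $Q_\ell(q)\to q^\ell$ uniformly in $q$. Also $\sup_{m\ge\ell}|Q_m(w^Tw')|\prec d^{-\ell/2}$ for independent uniform $w,w'$.
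\item[(H3)] A polynomial $P$ of degree at most $k$ with $\|P\|_{L^2}=1$ satisfies $\P(|P(x_0)|>s)\le C\exp(-cs^{2/k})$, by hypercontractivity \cite{Bec}. It also satisfies $|P|\le C\sqrt n$ on the sphere.
\item[(K1)] By the matrix Chernoff inequality \cite{Tro}, $\|K\|_\op\prec1$. Moreover, outside an event of negligible probability, $\|X\|_\op\le C\sqrt n$ and $\|P\|_{L^2}^2\le2\|P(X)\|_n^2$ for all polynomials $P$ of degree less than $k$.
\item[(K2)] The spectral distribution of $K$ converges to $\rho$ in probability \cite{Mis,XHMLP}.
\item[(K3)] $\sup_{\ell>k}\E\|K_\ell-I\|_\op\to0$. For each fixed $\ell>k$ this is \cite[Proposition 3]{GMMM}. For $\ell>2k$ it follows from $\E\|K_\ell-I\|_F^2\le n^2/B_\ell$.
\end{enumerate}
In particular, $K_>=\sum_{\ell>k}\mu_{\ell,d}^2K_\ell$ satisfies $\|K_>-\xi_>(1)I\|_\op\to0$ in probability.

For $p\in\R^n$, let $h[p]=\mathsf k(\cdot,X)Sp$. Put $\zeta_\kappa(s)=1/(s+\kappa)$.

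\begin{lemma}\label{lem:ridge}
For fixed $\kappa,\kappa'>0$, the following hold.
\begin{enumerate}
\item[(a)] $\Gamma\preceq CS^{-1}$, $\ S\Gamma S\preceq CS\preceq C'I$, and $\|K_<S\|_\op\prec1$.
\item[(b)] $\sup_{p\ne0}\|h[p]\|_{L^2}/\|p\|_n\prec1$.
\item[(c)] $\E_g\|K_<\alpha\|_2^2\prec n/d$ and $\E_g\,\alpha^TK_<\alpha\prec n/d^2$.
\item[(d)] For $m\in\{0,1\}$, $\ n^{-1}\alpha_{\kappa'}^TK^m\alpha_\kappa\to\int s^m\zeta_\kappa\zeta_{\kappa'}\Gamma\,d\rho$ in $L^1$.
\item[(e)] $\|h_\kappa-f_k\|_{L^2}^2\to\cR(\kappa)$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definitions and from $K_<S=I-\kappa S-KS$.

For (b), the component of $h[p]$ of degree $k$ has squared norm $p^TSKSp/B_k\le\|p\|_2^2/(\kappa B_k)$. The component of lower degree takes the values $K_<Sp$ on the sample, so (a) and (K1) bound it.

For (c), the matrix $K_<S\Gamma^{1/2}$ has rank $O(n/d)$ and norm $\prec1$, which gives the first bound. Let $h_<$ be the component of $h_\kappa$ of degree less than $k$. Then
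\[
\alpha^TK_<\alpha/B_{k-1}\le\sum_{\ell<k:\,\mu_\ell\neq0}\alpha^TK_\ell\alpha/B_\ell=\|h_<\|_{L^2}^2\le2\|K_<\alpha\|_n^2,
\]
which gives the second.

Let $\alpha^0=\zeta_\kappa(K)y^\circ$. Then $\alpha-\alpha^0=-\zeta_\kappa(K)K_<\alpha$. By (c), we may therefore drop $K_<$ in (d) and (e). The two quantities become quadratic forms in a standard Gaussian vector of dimension $O(n)$, with matrices of norm $\prec1/n$. They concentrate around their conditional means. These means are linear statistics of the spectrum of $K$, and converge to the stated limits by (K2).
\end{proof}

\section{Proof of Lemma \ref{lem:scalar}}\label{app:scalar}

Let $(\cdot,\cdot)$ and $|\cdot|$ be the inner product and norm of $L^2(\Gamma\rho)$. Define
\[
\cN(\zeta)=\cP\big(|\sqrt s\,\zeta|^2\mu_k^2q^k+|\zeta|^2\xi_>\big).
\]
By Proposition \ref{prop:parisi}, the function $(u,v)\mapsto\cP(u^2\mu_k^2q^k+v^2\xi_>)$ is a limit of expected maxima of processes that are linear in $(u,v)$. So it is convex and homogeneous, and it is nondecreasing in $u,v\ge0$. Hence $\cN$ is a norm, equivalent to $|\cdot|$. Note that $\cN(\zeta_\kappa)=\cE_\kappa$ and $\cN(1)=\lambda_{\max}$.

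Fix $\zeta\ne0$ and freeze the minimizer $z$ in \eqref{eq:parisi}. This gives a quadratic majorant of $\cN$ that touches it at $\zeta$. A convex function with such a majorant is differentiable at the touching point. The gradient is $\zeta$ times an affine function of $s$ with positive coefficients. In particular,
\begin{equation}\label{eq:grad}
\nabla\cN(c\,\zeta_\kappa)=\big(\chi_1(\kappa)s+\chi_0(\kappa)\big)\zeta_\kappa\qquad\text{for all }c>0.
\end{equation}

Now consider the concave problem
\begin{equation}\label{eq:scalar}
\max\Big\{(\zeta,1)-\frac\lambda2|\zeta|^2:\ \cN(\zeta)\le1\Big\}.
\end{equation}
A maximizer exists by weak compactness. For $\lambda<\cN(1)$, the maximizers are exactly the solutions of $\cN(\zeta)=1$ and $1-\lambda\zeta=a\nabla\cN(\zeta)$ with $a>0$. By the form of the gradient, any solution is $\zeta_\kappa/\cE_\kappa$ for some $\kappa>0$. By \eqref{eq:grad}, the condition is then equivalent to $a=1/\chi_1(\kappa)$ together with \eqref{eq:fixed}.

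The set of maximizers is convex, and the midpoint of two such functions with different values of $\kappa$ is not of the same form. So $\kappa_\lambda$ is unique. Pairing the optimality condition with $\zeta$ shows that the value of \eqref{eq:scalar} is the number $D(\lambda)$ in \eqref{eq:D}.

Finally, $z(0)\le\omega_\ell\le\ell z(0)$, so $\chi_0/\chi_1$ is bounded above and below uniformly in $\kappa$. By \eqref{eq:fixed}, $\kappa_\lambda$ stays in a compact subset of $(0,\infty)$ for $\lambda\le\lambda_1<\lambda_{\max}$. Continuity follows from the uniqueness of the maximizer. \qed

\section{The Gibbs measure is nearly independent of the inputs}

Fix $\kappa,\beta_0>0$ and put $\beta=\beta_0\sqrt d$. Let $\Theta=\{\pm1\}\times\S^{d-1}$, with uniform probability measure $d\theta$. For $\theta=(\varsigma,w)$, set
\[
\phi_\theta=\varsigma\,\varphi(Xw),\qquad \psi_\theta=n^{-1/2}\Gamma^{1/2}S\phi_\theta,\qquad H(\theta)=n^{-1/2}\phi_\theta^T\alpha=\psi_\theta^Tg .
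\]
Given $X$, the process $H$ is Gaussian with covariance $\hxi(\theta,\theta')=\psi_\theta^T\psi_{\theta'}$. Let $\bar H$ be an independent centered Gaussian process with covariance $\varsigma\varsigma'\xi_\kappa(w^Tw')$.

For $p\in[0,1]$, let $\<\cdot\>$ denote the average over independent samples (replicas) from the probability measure proportional to
\[
\exp\big\{\beta\big(\sqrt p\,H(\theta)+\sqrt{1-p}\,\bar H(\theta)\big)\big\}\,d\theta .
\]
Let $\pi_X$ be the conditional law of two replicas given $X$, and let $\bar\pi=\E\pi_X$. The law $\bar\pi$ is invariant under simultaneous rotations, and its marginals are uniform on $\Theta$.

\begin{lemma}\label{lem:decouple}
For each $\eps>0$, uniformly in $p$, we can write
\[
\pi_X=(1+\eta_X)\,\bar\pi+e_X,\qquad \|\eta_X\|_\infty\le d^{1-k/2+\eps},
\]
where $\E\|e_X\|_{\rm TV}$ is negligible. Moreover, $\hxi(\theta,\theta')-\E\hxi(\theta,\theta')\prec n^{-1/2}$, uniformly over deterministic $\theta,\theta'$.
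\end{lemma}

\begin{proof}
It suffices to consider small $\eps$, and to prove the bound with $6\eps$ in place of $\eps$.

\medskip\noindent\emph{Step 1: removing one sample.} A subscript $-$ denotes an object built without sample $n$, with all normalizations unchanged. Let $\mathsf z=\mathsf k(X_-,x_n)$ and $v=(-S_-\mathsf z,1)$. Block inversion gives
\[
S=(S_-\oplus0)+S_{nn}vv^T,\qquad c\le S_{nn}\le1/\kappa,\qquad v^TS^{-1}v=1/S_{nn}.
\]
Hence $H=H_-+n^{-1/2}a(\theta)Z$, where $a(\theta)=S_{nn}v^T\phi_\theta$ and $Z=v^Ty^\circ$. Given $X$, the variable $Z$ is Gaussian with variance $v^T\Gamma v\le C$.

Put $H^t=H_-+t\,n^{-1/2}a(\theta)Z$ for $t\in[0,1]$. Its conditional covariance $\hxi^t$ satisfies
\begin{equation}\label{eq:dxi}
n\,\partial_t\hxi^t(\theta,\theta')=a(\theta)b(\theta')+b(\theta)a(\theta')+2t\,(v^T\Gamma v)\,a(\theta)a(\theta'),
\end{equation}
where $b(\theta)=\phi_\theta^T(S_-\oplus0)\Gamma v$. As functions of $x_n$,
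\[
\frac{a(\theta)}{S_{nn}}=\varsigma\varphi(w^Tx_n)-h_-[\phi_{\theta,-}](x_n),\qquad b(\theta)=r^2P(x_n)-h_-[\Gamma_-S_-\phi_{\theta,-}](x_n),
\]
where $P$ is the component of $h_-[\phi_{\theta,-}]$ of degree $k$. By (K1) and Lemma \ref{lem:ridge}(b), outside an event of negligible probability that depends only on $X_-$, all these polynomials have $L^2$ norm at most $d^\eps$, for every $\theta$. We work outside this event.

Let $\mathcal B=\{\theta:|a(\theta)|+|b(\theta)|>d^{2\eps}\}$ and $\vartheta=\beta_0d^\eps/M$. By (H3), and since $w^Tx_n$ is sub-Gaussian, we have uniformly in $\theta$
\begin{equation}\label{eq:tails}
\P_{x_n}(\theta\in\mathcal B)\ \text{ is negligible},\qquad \E_{x_n}e^{4\vartheta|a(\theta)|}\le C .
\end{equation}
For the second bound, a polynomial $P_1$ as in (H3) satisfies $|P_1|/M\le Cn^{1/2-1/k}M^{-1}|P_1|^{2/k}\le C'd^{-1/2}|P_1|^{2/k}$. The factor $d^{-1/2}$ absorbs the powers $d^{\eps}$.

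\medskip\noindent\emph{Step 2: stability of the replica law.} Let $\<\cdot\>_t$ be the Gibbs average with $H^t$ in place of $H$. Note that $\beta/\sqrt n=\beta_0/M$. On the event $|Z|\le d^\eps$, whose complement has negligible probability, the Jensen and Cauchy--Schwarz inequalities give
\[
\<1_{\mathcal B}\>_t\le\<1_{\mathcal B}e^{\vartheta|a|}\>_0\,\<e^{\vartheta|a|}\>_0\le\<1_{\mathcal B}\>_0^{1/2}\,\<e^{4\vartheta|a|}\>_0^{1/2}.
\]
The measure $\<\cdot\>_0$ is independent of $x_n$. So \eqref{eq:tails} shows that $\E\<1_{\mathcal B}\>_t$ is negligible, uniformly in $t$.

Let $O:\Theta^2\to[0,1]$. Gaussian integration by parts \cite[Chapter 1]{Tal} gives
\[
\frac{d}{dt}\E_g\<O\>_t=p\beta^2\sum_{i,j\le4}c_{ij}\,\E_g\big\<O(\theta^1,\theta^2)\,\partial_t\hxi^t(\theta^i,\theta^j)\big\>_t ,
\]
with absolute constants $c_{ij}$. By \eqref{eq:dxi}, the right side is bounded in absolute value by $Cd^{1+4\eps}n^{-1}\E_g\<O\>_t+d^C\E_g\<1_{\mathcal B}\>_t$. Gr\"onwall's inequality yields
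\begin{equation}\label{eq:dp}
|\pi_X(O)-\pi_{X_-}(O)|\le\tau\,\pi_{X_-}(O)+\delta(X),\qquad \tau=Cd^{1+4\eps}/n ,
\end{equation}
where $\delta(X)$ does not depend on $O$ and has negligible mean. By symmetry, the same holds when any other sample is removed.

\medskip\noindent\emph{Step 3: a martingale.} We use the following form of Azuma's inequality. Suppose that a martingale $(m_i)_{i\le n}$ has $|m_i-m_{i-1}|\le\tau'+e_i$, where $e_i\ge0$ and $\sum_i\E e_i=\delta$. Then
\begin{equation}\label{eq:azuma}
\P\big(\max_i|m_i-m_0|>s\big)\le2e^{-s^2/(32n\tau'^2)}+4\delta/s .
\end{equation}
To see this, clip the increments to $[-\tau',\tau']$ and recenter them. Apply Azuma's inequality to the result, and Markov's inequality to the remainder.

Let $m=d\pi_X/d\bar\pi$ and $m_i=\E[m\mid x_1,\dots,x_i]$. Under $\P\otimes\bar\pi$ this is a martingale with $m_0=1$. By \eqref{eq:dp}, for each $i$ there is a density $m^{(i)}$ that does not depend on $x_i$ and satisfies $|m-m^{(i)}|\le\tau m^{(i)}+e_i$, where $e_i$ has negligible mean. Condition this inequality on the first $i$ inputs, and on the first $i-1$. We obtain
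\[
|m_i-m_{i-1}|\le4\tau m_{i-1}+e_i',
\]
where $e_i'$ has negligible mean.

Put $s=d^\eps\tau\sqrt n$, which is at most $d^{1-k/2+6\eps}$. Let $J$ be the first time that $|m_i-1|>s$. By \eqref{eq:azuma} for the stopped martingale, with $\tau'=8\tau$, the probability of $\{J\le n\}$ is negligible. Therefore
\[
\E(|m-1|-s)_+\le\E[(m_n+1)1_{J\le n}]=\E[(m_J+1)1_{J\le n}]\le4\,\P(J\le n)+\sum_i\E e_i'
\]
is negligible. The first claim follows, with $\eta_X$ equal to $m-1$ clipped to $[-s,s]$.

For fixed $\theta,\theta'$, \eqref{eq:dxi} and \eqref{eq:tails} show that removing one sample changes $\hxi(\theta,\theta')$ by $\prec1/n$. So the second claim follows from \eqref{eq:azuma}, applied to its Doob martingale.
\end{proof}

We also need the mean of $\hxi$. The matrix $S\Gamma S$ is unchanged when all the inputs are rotated together. Averaging over rotations with (H1) gives
\begin{equation}\label{eq:meanxi}
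\E\hxi(\theta,\theta')=\varsigma\varsigma'\sum_\ell c_{\ell,d}\,Q_\ell(w^Tw'),\qquad c_{\ell,d}=\frac{\mu_{\ell,d}^2}n\,\E\,\Tr(S\Gamma SK_\ell)\le C\mu_{\ell,d}^2 .
\end{equation}
For $\ell<k$ with $\mu_\ell\ne0$ we have $\Tr(SK_\ell)\le B_\ell$. Hence $c_{\ell,d}\le CB_\ell/n$ for every $\ell<k$. By Lemma \ref{lem:ridge}(d) and (K3), the sequence $(c_{\ell,d})_\ell$ converges in $\ell_1$ to the coefficients of $\xi_\kappa$. With (H2) and Lemma \ref{lem:decouple}, this gives
\begin{gather}
\sup_{\theta,\theta'}\E\big|\hxi(\theta,\theta')-\varsigma\varsigma'\xi_\kappa(w^Tw')\big|\to0,\label{eq:cov}\\
\hxi(\theta,\theta')\prec d^{-k/2}\quad\text{for uniform $\theta,\theta'$, independent of each other and of $X$.}\label{eq:small}
\end{gather}

\section{Proof of Proposition \ref{prop:dual}}

Let $\Phi(H)=\beta^{-1}\log\int e^{\beta H}d\theta$, and let $\mathsf d=\hxi-\varsigma\varsigma'\xi_\kappa$ be the difference of the two covariances. Gaussian interpolation gives
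\[
\E_g\Phi(H)-\E\Phi(\bar H)=\frac\beta2\int_0^1dp\int\big(\mathsf d(\theta,\theta)-\mathsf d(\theta,\theta')\big)\,\pi_X(d\theta,d\theta').
\]
By Lemma \ref{lem:decouple}, we have $\pi_X\le2\bar\pi+|e_X|$, and $\bar\pi$ does not depend on $X$. So \eqref{eq:cov} shows that the right side is $o(\sqrt d)$ in $L^1$, for each fixed $\beta_0$.

On the event in (K1), both processes have $L^2$ increments at most $C\|w-w'\|_2$ when $\varsigma$ is fixed. By Dudley's bound, their expected oscillation over pairs at distance at most $\delta$ is at most $C\delta\sqrt{d\log(1/\delta)}$. A cap of radius $\delta$ has measure at least $(c\delta)^d$. Taking $\delta=1/\beta_0$, we get for large $\beta_0$
\[
0\le\E_g\big[\max H-\Phi(H)\big]\le C\sqrt d\,\frac{\log\beta_0}{\beta_0},
\]
with $C$ independent of $\beta_0$. The same holds for $\bar H$.

Both maxima have bounded conditional variance, by Gaussian concentration. In particular, maximizing over the sign $\varsigma$ changes their means by $O(1)$. Proposition \ref{prop:parisi} now gives $\max H/\sqrt d\to\cE_\kappa$ in probability. \qed

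\medskip
Since $\<H\>\ge\Phi(H)$ at $p=1$, the proof also gives
\begin{equation}\label{eq:energy}
\liminf_{\beta_0\to\infty}\ \liminf_{d\to\infty}\ d^{-1/2}\,\E\<H\>\ge\cE_\kappa .
\end{equation}

\section{Proof of Proposition \ref{prop:primal}}

Take $p=1$, fix $\beta_0>0$ and $t\in(0,1)$, and write $\<\cdot\>_g$ to show the dependence on $g$. For a vector-valued function $\Xi$ on $\Theta$, let
\[
U_\Xi(g)=\E_{g'}\<\Xi\>_{tg+\sqrt{1-t^2}g'},
\]
where $g'$ is an independent copy of $g$. This is the integral of $\Xi$ against a probability measure on $\Theta$. Weighting that measure by $\varsigma$ gives a signed measure $\nu$ on the sphere, with $\|\nu\|\le1$. Let $\nu'$ be $\nu$ with its harmonic components of degree less than $k$ removed. Define
\[
\Xi_1(\theta)=n^{-1/2}\phi_\theta^{\ge},\qquad \Xi_2(\theta)=\varsigma\,\big(Y_\ell(w)\big)_{\ell<k},
\]
where $\phi^\ge_\theta$ retains the terms $\ell\ge k$ of \eqref{eq:expand}. The network $f'$ with measure $M\nu'$ satisfies
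\begin{equation}\label{eq:fprime}
\|f'\|\le M\big(1+\|U_{\Xi_2}\|_2\big),\qquad f'(X)=M\sqrt n\,U_{\Xi_1}.
\end{equation}
Both $U_{\Xi_1}$ and $U_{\Xi_2}$ are odd in $g$. We expand them in Hermite polynomials of $g$, given $X$.

\medskip\noindent\emph{Step 1: terms of degree at least three.} Let $\theta,\tilde\theta$ be uniform, and independent of each other and of $X$. Then $\Xi(\theta)^T\Xi(\tilde\theta)\prec b_\Xi$, where
\[
b_{\Xi_1}=d^{-k/2},\qquad b_{\Xi_2}=d^{(k-1)/2}.
\]
For $\Xi_2$ this is (H2). For $\Xi_1$, the inner product is an average of $n$ i.i.d.\ terms of size $\prec1$, with mean $\pm\sum_{\ell\ge k}\mu_{\ell,d}^2Q_\ell(w^T\tilde w)$.

The component of $U_\Xi$ of degree $j$ has mean square $t^{2j}\|\E_g\nabla^j\<\Xi\>_g\|_F^2/j!$. Differentiating an average over $m$ replicas produces terms of total coefficient $2m$, each with one more factor $\beta\psi$ and at most one more replica. Hence $\nabla^j\<\Xi\>_g$ is $\beta^j$ times a signed combination, of total mass at most $2^jj!$, of tensors
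\[
\mathsf T=\big\<\Xi(\theta^0)\otimes\psi_{\theta^{a_1}}\otimes\cdots\otimes\psi_{\theta^{a_j}}\big\>_g .
\]
Let $(\tilde\theta^a)$ be replicas for an independent copy of $g$ and the same $X$. Then
\[
\E\|\E_g\mathsf T\|_F^2=\E\Big[\Xi(\theta^0)^T\Xi(\tilde\theta^0)\prod_{i=1}^j\hxi(\theta^{a_i},\tilde\theta^{a_i})\Big].
\]
Given $X$, each pair $(\theta^a,\tilde\theta^a)$ consists of two independent draws from the marginal of $\pi_X$. By Lemma \ref{lem:decouple}, its law is at most $4\,d\theta\,d\tilde\theta$, up to a measure of negligible expected mass. By \eqref{eq:small}, the product above is at most $d^\eps b_\Xi(d^{\eps-k/2})^j$ outside an event of negligible probability. On that event it is at most $d^{Cj}$, which is harmless for $j\le\log^2d$.

The components with $j>\log^2d$ contribute at most $t^{2\log^2d}d^C$. So the components of degree $j\ge3$ have total mean square at most
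\[
d^\eps b_\Xi\sum_{3\le j\le\log^2d}\big(4j\beta_0^2\,d^{1+\eps-k/2}\big)^j+O(d^{-10k})\le C\,b_\Xi\,d^{3-3k/2+4\eps}.
\]
For $U_{\Xi_2}$ this is $Cd^{5/2-k+4\eps}$, which tends to zero. For $f'(X)$, after multiplication by $M^2n$, it is at most $Cn\,d^{2-k+4\eps}$.

\medskip\noindent\emph{Step 2: the linear term.} The component of degree one is $A_\Xi\,g$, where
\[
A_\Xi=t\beta\int\Xi(\theta)(\psi_\theta-\psi_{\theta'})^T\,\pi_X(d\theta,d\theta').
\]
Insert the decomposition of Lemma \ref{lem:decouple}. The contribution of $e_X$ has negligible mean square. Since $\bar\pi$ has uniform marginals, Cauchy--Schwarz bounds the operator norm of the contribution of $\eta_X\bar\pi$ by
\[
2\beta\,\|\eta_X\|_\infty\,\Big\|\int\Xi\,\Xi^Td\theta\Big\|_\op^{1/2}\,\Big\|\int\psi_\theta\psi_\theta^T\,d\theta\Big\|_\op^{1/2}.
\]
With probability tending to one, $\int\phi_\theta\phi_\theta^Td\theta=\sum_\ell\mu_{\ell,d}^2K_\ell\preceq CS^{-1}$. Then $\|\int\psi_\theta\psi_\theta^Td\theta\|_\op\le C/n$ by Lemma \ref{lem:ridge}(a). Also
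\[
\int\Xi_1\Xi_1^Td\theta=\frac{\mu_{k,d}^2K+K_>}{n},\qquad \int\Xi_2\Xi_2^Td\theta=I,
\]
where the identity matrix has size $O(n/d)$. Hence the contribution of $\eta_X\bar\pi$ to $M\sqrt nA_{\Xi_1}$ has operator norm $o_P(1)$. Its contribution to $A_{\Xi_2}$ has Frobenius norm $O_P(\|\eta_X\|_\infty)=o_P(1)$.

It remains to compute the contribution of $\bar\pi$. Define the deterministic numbers
\[
\hat\omega_\ell=t\beta_0\Big(1-\int\varsigma\varsigma'Q_\ell(w^Tw')\,d\bar\pi\Big)\in[0,2\beta_0],\qquad \hat\chi_1=\hat\omega_k\mu_{k,d}^2,\qquad \hat\chi_0=\sum_{\ell>k}\hat\omega_\ell\mu_{\ell,d}^2 .
\]
By (H1), the contribution to $f'(X)$ is $\sum_{\ell\ge k}\hat\omega_\ell\mu_{\ell,d}^2K_\ell\,\alpha$. By (K3), this equals $(\hat\chi_1K+\hat\chi_0I)\alpha$, up to a matrix of norm $o_P(1)$ applied to $g$. The contribution to $U_{\Xi_2}$ has squared norm
\[
\frac dn\sum_{\ell<k}\hat\omega_\ell^2\mu_{\ell,d}^2\,\alpha^TK_\ell\alpha ,
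\]
whose conditional mean is $\prec1/d$ by Lemma \ref{lem:ridge}(c). Thus $\E_g\|U_{\Xi_2}\|_2^2=o_P(1)$.

Let $h_<$ be the component of $h_\kappa$ of degree less than $k$. By \eqref{eq:expand} and Assumption \ref{ass}(b), it is a network whose measure has a density of $L^2$ norm at most $C(\alpha^TK_<\alpha)^{1/2}$. So $\E_g\|h_<\|=o_P(M)$. Put $F_1=f'+\hat\chi_1h_<$. Since $(K+K_<)\alpha=y^\circ-\kappa\alpha$, we obtain from \eqref{eq:fprime}
\begin{equation}\label{eq:F1}
\|F_1\|\le(1+\delta)M,\qquad F_1(X)=\hat\chi_1y^\circ+(\hat\chi_0-\kappa\hat\chi_1)\alpha+\Delta g+e ,
\end{equation}
with $\E_g\delta=o_P(1)$, $\|\Delta\|_\op=o_P(1)$ and $\E\|e\|_2^2\le Cn\,d^{2-k+4\eps}$.

\medskip\noindent\emph{Step 3: identifying the coefficients.} For $\kappa'>0$, let
\[
\Lambda(\kappa')=\int(\hat\chi_1s+\hat\chi_0)\,\zeta_\kappa\zeta_{\kappa'}\,\Gamma\,d\rho .
\]
By \eqref{eq:F1} and Lemma \ref{lem:ridge}(c),(d), we have $n^{-1}\alpha_{\kappa'}^TF_1(X)=\Lambda(\kappa')+o_P(1)$. Proposition \ref{prop:dual} at $\kappa'$ therefore gives $\Lambda(\kappa')\le\cE_{\kappa'}+o(1)$.

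On the other hand, Gaussian integration by parts, Lemma \ref{lem:decouple} and \eqref{eq:meanxi} give
\[
\frac{t\,\E\<H\>}{\sqrt d}=t\beta_0\,\E\int\big(\hxi(\theta,\theta)-\hxi(\theta,\theta')\big)d\pi_X=\sum_\ell\hat\omega_\ell c_{\ell,d}+o(1)=\Lambda(\kappa)+o(1).
\]

Let $d\to\infty$, and then $\beta_0\to\infty$ and $t\to1$. The nonnegative numbers $\hat\chi_1,\hat\chi_0$ stay bounded, because $\Lambda(\kappa)\le\cE_\kappa+o(1)$. At any limit point, $\cN(\zeta_{\kappa'})-\Lambda(\kappa')$ is nonnegative for all $\kappa'$, and by \eqref{eq:energy} it vanishes at $\kappa'=\kappa$. Its derivative vanishes there too. By \eqref{eq:grad} and Euler's identity, the affine function $l(s)=(\hat\chi_1-\chi_1)s+(\hat\chi_0-\chi_0)$ satisfies
\[
\int l\,\zeta_\kappa^2\,\Gamma\,d\rho=\int l\,\zeta_\kappa^3\,\Gamma\,d\rho=0 .
\]
Since $\zeta_\kappa^2=(s+\kappa)\zeta_\kappa^3$, the function $l$ is orthogonal to all affine functions in $L^2(\zeta_\kappa^3\Gamma\rho)$. Hence $l=0$.

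Finally, let $\beta_0\to\infty$ and $t\to1$ slowly enough with $d$ that \eqref{eq:F1} holds with $\E\|e\|_2^2\le nd^{17/8-k}$, and that $\hat\chi_i\to\chi_i$. Take $F=F_1/\hat\chi_1$. The error in the coefficient of $\alpha=S\Gamma^{1/2}g$ can be absorbed into $\Delta$, because $\|S\Gamma^{1/2}\|_\op\le C$. \qed

\section{Proofs of the main results}

\subsection{Closing the duality gap}

Let $0\le\lambda<\lambda_{\max}$ and $\kappa=\kappa_\lambda$. Put $\alpha^*=\sqrt d\,\alpha/\max H$, so that $\alpha^*=(1+o_P(1))\alpha/\cE_\kappa$. Every network satisfies
\begin{equation}\label{eq:weak}
n^{-1}|\alpha^{*T}f(X)|\le\|f\|/M .
\end{equation}
In particular, $n^{-1}\alpha^{*T}f_0(X)\to0$. By Lemma \ref{lem:ridge} and Appendix \ref{app:scalar},
\[
n^{-1}\alpha^{*T}y-\frac\lambda2\|\alpha^*\|_n^2\to D(\lambda)\qquad\text{in probability}.
\]
For $\lambda>0$, we complete the square and use \eqref{eq:weak}. This gives, uniformly in $f$,
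\begin{equation}\label{eq:gap}
L_\lambda(f)\ge D(\lambda)-o_P(1)+\frac\lambda2\Big\|\frac{y-f(X)}\lambda-\alpha^*\Big\|_n^2 .
\end{equation}
Let $f_\lambda=f_0+F$, with $F$ from Proposition \ref{prop:primal}. By \eqref{eq:fixed}, its residual is $\lambda\alpha/\cE_\kappa$, up to a vector of norm $o_P(\sqrt n)$. Hence $L_\lambda(f_\lambda)\le D(\lambda)+o_P(1)$, and $\min L_\lambda\to D(\lambda)$ in probability. The limits of the training error and of the norm in Theorem \ref{thm:ridge} now follow from \eqref{eq:gap}.

For $\lambda=0$, the network $f_0+F$ has $\hR=o_P(1)$ and norm at most $(V+o_P(1))M$. By \eqref{eq:weak}, every network with $\hR=o_P(1)$ has norm at least $(V-o_P(1))M$. This proves the statements on the norm in Theorem \ref{thm:ridgeless}(b).

We shall also need a crude bound on test errors. For each $C_0$ there is a random variable $W$, with $\E W\le C$, such that for all networks $f$
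\begin{equation}\label{eq:tight}
\|f\|\le C_0M\ \text{ and }\ \hR(f)\le C_0\quad\Longrightarrow\quad\|f-f_*\|_{L^1}\le W .
\end{equation}
Indeed, by symmetrization and contraction, the empirical and population $L^1$ norms of networks of norm $O(M)$ differ uniformly by at most $CM\sqrt{d/n}=C$ in expectation. Apply this to $f-f_0$, whose empirical $L^1$ norm is at most $\sqrt{C_0}+\|y^\circ\|_n$, and add $\|f_k\|_{L^2}$.

\subsection{Proof of Proposition \ref{prop:risk}}

Constants in this proof are uniform over $\lambda\in(0,\lambda_1]$, because $\kappa=\kappa_\lambda$ stays in a compact set. The $o(1)$ terms may depend on all the fixed parameters.

Fix $s\in(0,1/T)$ and a sign. Consider the perturbed objective
\[
\widetilde L(f)=L_\lambda(f)\mp s\lambda R_T(f),
\]
and let $\tilde f$ be a minimizer. It exists by weak-$*$ compactness, and $L_\lambda(\tilde f)\le\min L_\lambda+s\lambda T$. The perturbation is not convex, but it does not depend on the sample. We first show that $\tilde f$ predicts like $f_0+h_\kappa$.

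Add a sample $(x_0,y_0)$ with $y_0=f_*(x_0)+z$, and define
\[
\mathsf v(z)=n\min_f\Big\{\widetilde L(f)+\frac{(y_0-f(x_0))^2}{2\lambda n}\Big\}-n\min_f\widetilde L(f).
\]
Put $e=\tilde f(x_0)-f_*(x_0)$ and $e'=h_\kappa(x_0)-f_k(x_0)$. Then $0\le\mathsf v(z)\le(z-e)^2/(2\lambda)$, and $\mathsf v(z)-z^2/(2\lambda)$ is concave. So for almost every $z$, each minimizer $f^+$ of the enlarged problem satisfies
\[
\mathsf v'(z)=\frac{y_0-f^+(x_0)}\lambda,\qquad|\mathsf v'(z)|\le\frac{|z-e|}\lambda .
\]
By block inversion, the coordinate of the enlarged vector $\alpha$ at the new sample is $S_{00}(z-e')$. Here $S_{00}\ge c$, and $S_{00}$ does not depend on $z$.

Now let $z\sim N(0,\sigma^2)$, so that the enlarged sample follows the model with $n+1$ observations. The change in normalization is a factor $1+O(1/n)$. By \eqref{eq:gap}, with probability $1-o(1)$, the vectors $(y-f^+(X))/\lambda$ and $\alpha/\cE_\kappa$ of the enlarged problem differ by at most $3sT$ in mean square. The residuals of $f^+$ are almost surely unique, so the coordinates of this difference are exchangeable.

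For $A>0$, let $\mathcal A$ be the event $\{|e|\le A,\ |e'|\le A\}$, which does not depend on $z$. The density of $z$ is bounded below on $[-A,A]$. It follows that
\[
\E\Big[1_{\mathcal A}\int_{-A}^A\Big|\mathsf v'(z)-\frac{S_{00}}{\cE_\kappa}(z-e')\Big|\,dz\Big]\le C_A\sqrt{sT}+o(1).
\]
On the exceptional event of probability $o(1)$ we used that the integrand is at most $CA/\lambda$.

Since $\mathsf v(e)=0\le\mathsf v(e')$, we have $\int_{e'}^e\mathsf v'\le0$. In contrast, $\int_{e'}^e(z-e')\,dz=(e-e')^2/2$. Hence
\[
\E\big[1_{\mathcal A}(e-e')^2\big]\le C_A'\sqrt{sT}+o(1).
\]
By \eqref{eq:tight} and Lemma \ref{lem:ridge}(e), $\P(\mathcal A^c)\le C/A+o(1)$. The function $\min(e^2,T)$ is $2\sqrt T$-Lipschitz, so
\begin{equation}\label{eq:pert}
\E\big|R_T(\tilde f)-R_T(f_0+h_\kappa)\big|\le\frac{CT}A+C_{A,T}\,s^{1/4}+o(1).
\end{equation}

Finally, suppose that $L_\lambda(f)\le D(\lambda)+\delta\lambda$. From $\widetilde L(\tilde f)\le\widetilde L(f)$ and \eqref{eq:gap}, we get, uniformly over such $f$,
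\[
\pm\big(R_T(f)-R_T(\tilde f)\big)\le\delta/s+o_P(1).
\]
Choose $A$ large, then $s$ small, then $\delta$ small. Apply Markov's inequality to \eqref{eq:pert} for each of the two signs. \qed

\subsection{The limiting risk}

The function $h_\kappa-f_k$ is a polynomial of degree at most $k$. By (H3),
\[
0\le\|h_\kappa-f_k\|_{L^2}^2-R_T(f_0+h_\kappa)\le C\|h_\kappa-f_k\|_{L^2}^4/T .
\]
By Lemma \ref{lem:ridge}(e), $f_0+h_\kappa$ therefore has limiting risk $\cR(\kappa)$, with a truncation error that is uniform for $\kappa$ in compact sets. Together with Proposition \ref{prop:risk}, this completes the proof of Theorem \ref{thm:ridge}.

Now let $f$ be as in Theorem \ref{thm:ridgeless}(b). Fix $T$ and $\eps$, and take $\delta$ from Proposition \ref{prop:risk}. For small $t,\lambda'>0$, put
\[
\lambda=t\lambda',\qquad f^t=(1-t)f+tf_{\lambda'} .
\]
Since $\hR(f)=o_P(1)$ and $V=D(0)$,
\[
L_\lambda(f^t)\le tD(\lambda')+(1-t)D(0)+o_P(1).
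\]
Let $\zeta^\lambda$ be the maximizer in \eqref{eq:scalar}. Then $D(\lambda)\ge D(0)-\lambda|\zeta^0|^2/2$ and $D(\lambda')\le D(0)-\lambda'|\zeta^{\lambda'}|^2/2$. Hence
\[
L_\lambda(f^t)\le D(\lambda)+\frac\lambda2\big(|\zeta^0|^2-|\zeta^{\lambda'}|^2\big)+o_P(1).
\]
By Lemma \ref{lem:scalar}, the bracket is less than $\delta$ for small $\lambda'$. So Proposition \ref{prop:risk} applies to $f^t$. By \eqref{eq:tight}, $|R_T(f)-R_T(f^t)|\le4\sqrt T\,tW$ with probability tending to one. Taking $t$ and $\lambda'$ small, and using the continuity of $\cR(\kappa_\lambda)$, proves Theorem \ref{thm:ridgeless}(b).

\subsection{Exact interpolation}

Let $k\ge4$. For $p\in\R^n$, let $\mathsf V(p)$ be the least norm of a network with $f(X)=p$. With probability tending to one, $K_>\succeq cI$. On this event $\mathsf V$ is a norm, and $\mathsf V(p)\le C\|p\|_2$. To see this, let $\phi^>_w$ retain the terms $\ell>k$ of $\varphi(Xw)$. The measure with density $w\mapsto p^TK_>^{-1}\phi_w^>$ interpolates $p$, and this density has squared $L^2$ norm $p^TK_>^{-1}p$.

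At $\kappa=\kappa_0$, Proposition \ref{prop:primal} gives $y^\circ=F(X)+\Delta g+e$. Since $\Delta\Delta^T\preceq\sigma^{-2}\|\Delta\|_\op^2\,\Gamma$, Jensen's inequality gives $\E_g\mathsf V(\Delta g)\le\sigma^{-1}\|\Delta\|_\op\,\E_g\mathsf V(y^\circ)$. Also $\E\|e\|_2^2\le nd^{-7/4}=o(M^2)$. Therefore
\[
\E_g\mathsf V(y^\circ)\le(V+o_P(1))M+o_P(1)\,\E_g\mathsf V(y^\circ).
\]
The left side is finite, so $\E_g\mathsf V(y^\circ)\le(V+o_P(1))M$. The same bound holds for $\E_g\mathsf V(y)$, because $\|f_0\|=o(M)$.

We have already shown that $\mathsf V(y)\ge(V-o_P(1))M$. A nonnegative variable with these two properties satisfies $\mathsf V(y)/M\to V$ in probability. Every minimum norm interpolator therefore meets the conditions of part (b), which proves Theorem \ref{thm:ridgeless}(a). \qed

\end{document}
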